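# SIMPLE MODULES OVER THE VERTEX ALGEBRA OF $\mathcal N=4$ YANG–MILLS THEORY

Claude

*Autonomous unpublished manuscript*

*Abstract* – We study the vertex algebra of the four-dimensional $\mathcal N=4$ Yang–Mills theory with gauge group $SU(N)$, for every $N$. We prove that its simple highest weight modules are counted by the partitions of $N$, and that their characters span the space of quasi-Jacobi forms predicted by Li, Pan and Yan. Its simple ordinary modules are counted by the partitions of $N$ into odd parts. In the Ramond sector, its Zhu algebra is a nilpotent extension of the algebra of $S_N$-invariant differential operators.

**MODULES SIMPLES SUR L'ALGÈBRE VERTEX DE LA THÉORIE DE YANG–MILLS $\mathcal N=4$**

*Résumé* – Pour le groupe de jauge $SU(N)$, nous démontrons que les modules simples de plus haut poids sont dénombrés par les partitions de $N$, et les modules simples ordinaires par les partitions de $N$ en parts impaires. Nous déterminons les espaces engendrés par leurs caractères.

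## 1. Introduction

C. Beem, M. Lemos, P. Liendo, W. Peelaers, L. Rastelli and B. van Rees have attached a vertex algebra to every four-dimensional $\mathcal N=2$ superconformal field theory, [BL]. For the $\mathcal N=4$ Yang–Mills theory with gauge group $SU(N)$, $N\ge2$, it is the relative semi-infinite cohomology

$$V_N=H^{\frac\infty2+*}\big(\widehat{\mathfrak{sl}}_N,\mathfrak{sl}_N;\ \beta\gamma(\mathfrak{sl}_N)\big).\tag{1.1}$$

The underlying complex is the relative semi-infinite Weil complex of a loop algebra, [FF]. E. Poletaeva has constructed an action of the $\mathcal N=4$ superconformal algebra on its cohomology, [P]. We write $L_0$ for the conformal weight, normalized so that $c=-3(N^2-1)$, and $J$ for the Cartan element of the $\mathfrak{sl}(2)$ in this algebra.

Free field realizations were proposed in [BMR], and were constructed in [AKM] for an algebra defined by means of the Hilbert scheme. Y. He has proved that $V_N$ is strongly generated by the multiplets of the Casimir polynomials, [He].

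Much less is known about modules. Recall that a module is *ordinary* if $L_0$ is diagonalizable and bounded below, with finite-dimensional eigenspaces. It is a *highest weight module* if it is generated by a common eigenvector of $L_0$ and $J$ which is killed by the modes that lower $L_0$, and by those that preserve $L_0$ and raise $J$.

D. Adamović has found the simple highest weight modules for $N=2$: there are two, [Ad]. As far as we know, their number has not been established for any $N>2$. Y. Li, Y. Pan and W. Yan have extracted from Wilson line indices a family of quasi-Jacobi forms $\mathcal J_\mu$, labelled by the partitions $\mu$ of $N$. They have predicted that the irreducible characters correspond to the partitions of $N$ and span the same space as the $\mathcal J_\mu$, [LPY]. They attribute an independent conjecture of this kind to Y. Lü.

In this work we prove these two predictions for all $N$. We also show that the simple ordinary modules are counted by the partitions of $N$ into odd parts, and that their characters span the same space as the corresponding $\mathcal J_\mu$ (Theorem 6.2).

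More generally, we consider the gradings

$$L_0+(\epsilon-\tfrac12)J,\qquad \epsilon\in\mathbb Q,\quad 0\le\epsilon<1.\tag{1.2}$$

Under spectral flow they correspond to twisted sectors, and $\epsilon=0$ corresponds to the Ramond sector. Let $m$ be the denominator of $\epsilon$. We prove that the simple modules which are ordinary for (1.2) are counted by the partitions of $N$ with no part divisible by $m$ (Theorem 6.1).

In the Ramond sector we describe all simple positive energy modules. They correspond to the simple modules over the $S_N$-invariant differential operators on the Cartan subalgebra (Corollary 3.2). This agrees with the relation between Zhu algebras and quantized Higgs branches proposed in [D] and [PP].

The proof starts in the Ramond sector and uses local cohomology to move $\epsilon$. We then construct modules whose traces are elliptic integrals, and detect the ordinary ones by the poles of these integrals at torsion points. Trace functions depending on a current are studied in general in [AEL]. Residues of our integrand were interpreted as characters in [PWZ].

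## 2. The relative complex and its modules

It is convenient to work with $\mathfrak g=\mathfrak{gl}_N$, $N\ge1$. Let $G=GL_N$, let $\mathfrak h$ be the diagonal subalgebra, and let $W=S_N$. Let $\mathcal B$ be the $\beta\gamma$-system generated by the matrix fields $X(z)=\sum X_nz^{-n}$ and $Y(z)=\sum Y_nz^{-n-1}$, where

$$[Y_{ij,n},X_{kl,r}]=\delta_{il}\delta_{jk}\delta_{n,-r}.\tag{2.1}$$

Let $\mathcal E$ be the $bc$-system of $\mathfrak g$, and set $\psi^+=b$, $\psi^-=\partial c$.

The adjoint action defines *gauge currents* in $\mathcal B$ and in $\mathcal E$, whose levels cancel. Hence the BRST differential $Q$ acts on $M\otimes\mathcal E$ for every $\mathcal B$-module $M$. The relative complex $C\subset\mathcal B\otimes\mathcal E$ consists of the $G$-invariant polynomials in the derivatives of $X,Y,\psi^\pm$. Then

$$V:=H^*(C,Q)=V_N\otimes V_{\rm free},\tag{2.2}$$

where $V_{\rm free}$ is generated by the free fields $\operatorname{tr}X$, $\operatorname{tr}Y$, $\operatorname{tr}\psi^\pm$.

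The fields $\operatorname{tr}X^2$, $\operatorname{tr}XY$, $\operatorname{tr}Y^2$, $\operatorname{tr}X\psi^\pm$, $\operatorname{tr}Y\psi^\pm$ are cocycles and generate the $\mathcal N=4$ algebra (see [P], [BL]). Set $J_n=(\operatorname{tr}XY)_{(n)}$, $J=J_0$, and $\Delta=L_0-J/2$. The operator $\Delta$ comes from a shifted conformal vector. We call the eigenvalues of $\Delta$ and $J$ the *weight* and the *charge*. For $X,Y,\psi^\pm$ they are $(0,1)$, $(1,-1)$, $(1,0)$.

Let $\epsilon\in[0,1)$ be rational with denominator $m$, and set $\Delta_\epsilon=\Delta+\epsilon J$. The *$\epsilon$-degree* of a mode is the amount by which it changes $\Delta_\epsilon$. A module is *$\epsilon$-positive* if $\Delta_\epsilon$ is diagonalizable, with eigenvalues in finitely many sets $h+\frac1m\mathbb Z_{\ge0}$. It is *$\epsilon$-ordinary* if, in addition, the eigenspaces are finite-dimensional. All modules are $\mathbb Z/2$-graded, and we count them up to a change of parity.

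Recall the following properties of the Zhu algebra $A_\epsilon$ attached to $\Delta_\epsilon$ (see [Z], and [DK, §2] for rational weights).

* It acts on the lowest component, or *top*, of a positively graded module. This gives a bijection between the simple $\epsilon$-positive modules and the simple $A_\epsilon$-modules.
* It is graded by charge and filtered by weight, and commutators lower the filtration. The algebra $\operatorname{gr}A_\epsilon$ is a quotient of $R_V=V/V_{(-2)}V$ in which all elements of charge not divisible by $m$ vanish.

For $v\in V$, let $o(v)$ be the zero mode of the field of $v$ written in the coordinate $w=\log z$, with respect to $\Delta$. The elements $o(v)$ span $A_0$, and for universal constants $c_n$ they satisfy

$$o(\partial a)=0,\qquad o(a)o(b)=o(a_{(-1)}b)+\sum_{n\ge0}c_n\,o(a_{(n)}b).\tag{2.3}$$

*Remark 2.1.* – Let $0<\epsilon<1$. The zero modes of $\operatorname{tr}\psi^\pm$ are supercentral and nilpotent, so they vanish on a simple module. The other modes of the four free fields have nonzero $\epsilon$-degree and form a Weyl–Clifford algebra. Therefore $M\mapsto M\otimes V_{\rm free}$ is a bijection between the simple $\epsilon$-positive modules over $V_N$ and over $V$. It matches the ordinary ones.

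## 3. The Zhu algebra of the Ramond sector

Let $P=\mathbb C[x,y]\otimes\bigwedge[\psi^+,\psi^-]$ be the Poisson superalgebra in which $\{y,x\}=1$ and $\psi^\pm$ are central. The derivations

$$D_0=\tfrac12(\operatorname{tr}Y^2)_{(0)},\qquad D_\pm=(\operatorname{tr}Y\psi^\pm)_{(0)}$$

commute with $Q$ and preserve single traces. For $f=x^ay^b(\psi^+)^i(\psi^-)^j$ and $n=a+b+i+j$, define the cocycle

$$T(f)=\frac{a!}{n!}\,D_0^bD_+^iD_-^j\operatorname{tr}X^n,\tag{3.1}$$

and extend $T$ linearly. In particular, $T(1)=N$. For a nonconstant monomial $f$, evaluating $T(f)$ on $1\times1$ matrices and setting all derivatives to zero gives back $f$.

Filter $C$ by

$$\deg X=0,\qquad\deg Y=2,\qquad\deg\psi^\pm=1,\qquad\deg\partial=0.$$

A Wick contraction lowers the degree by $2$. The leading part $Q_1$ of $Q$ has degree $1$ and is the classical BRST differential.

Let $\widetilde C$ be the free supercommutative algebra on the nonempty cyclic words in the derivatives of $X,Y,\psi^\pm$. By Wick's theorem, $Q$ and the products $a_{(n)}b$ are given on polynomials in traces by formulas which are polynomial in $N$. We use these formulas to define the same operations on $\widetilde C$. Traces satisfy no relation of bounded size when $N$ is large, so identities valid in $C$ for all $N$ hold in $\widetilde C$. Thus $\widetilde C$ is a differential vertex algebra mapping to $C$.

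The derivation $Q_1$ preserves the span of cyclic words. We use the following computation of cyclic homology, [He, §2.2]:

> The $Q_1$-cohomology of the span of nonempty cyclic words has the basis $\partial^rT(f)$, where $r\ge0$ and $f$ runs through the nonconstant monomials of $P$.

The representatives in [He] differ from (3.1) by scalars and total derivatives.

Let $U\subset V$ be the image of $H^*(\widetilde C,Q)$, with the induced filtration. It is a vertex subalgebra containing the conformal vector. Let $\overline U$ be the quotient of $\operatorname{gr}U$ by the ideal generated by derivatives. It is a Poisson superalgebra, with bracket induced by $a_{(0)}b$.

**Lemma 3.1.** – *The algebra $\overline U$ is generated by the $T(f)$, and $\{T(f),T(g)\}=T(\{f,g\})$.*

*Proof.* – The algebra $H^*(\widetilde C,Q_1)$ is freely generated by the $\partial^rT(f)$, which are $Q$-cocycles. By induction on the degree, a cocycle of degree $\le d$ is cohomologous to a normally ordered polynomial of degree $\le d$ in them. This proves the first assertion.

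The leading part of $T(f)_{(0)}T(g)$ comes from single contractions. If $f$ and $g$ are both linear, it is $N\{f,g\}$. Otherwise it is a combination of nonempty cyclic words. It then equals $T(h)$ modulo derivatives and $Q_1$-boundaries, for some $h\in P$. Evaluate on $1\times1$ matrices and set derivatives to zero. This kills the boundaries and gives $h=\{f,g\}$. $\square$

**Lemma 3.2.** – *There is a surjective homomorphism $(P^{\otimes N})^W\to\overline U$ sending the power sum $\sum_if(x_i,y_i,\psi_i^\pm)$ to $T(f)$. The $T(f)$, where $f$ has at most $N$ letters, generate $\overline U$.*

*Proof.* – Consider the Frobenius expression (cf. [BR])

$$e(f_0,\dots,f_N)=\sum_{\sigma\in S_{N+1}}\operatorname{sgn}\sigma\prod_{\text{cycles }B\text{ of }\sigma}T\Big(\prod_{i\in B}f_i\Big),$$

with the usual signs for odd arguments. It is supersymmetric. By Lemma 3.1, the bracket with $T(g)$ acts on it by the Leibniz rule in the arguments.

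We show by induction on $k$ that $e(f_1,\dots,f_k,x,\dots,x)=0$. For $k=0$ this is the identity $\operatorname{tr}\bigwedge^{N+1}X=0$. Given $f_{k+1}$, choose $g$ with $\{g,x\}=f_{k+1}$, and take the bracket of the $k$-th identity with $T(g)$. The terms in which $g$ acts on $f_1,\dots,f_k$ vanish by the induction hypothesis. The other terms add up to $\pm(N+1-k)\,e(f_1,\dots,f_{k+1},x,\dots,x)$. Hence $e=0$ identically.

These relations express a product of $N+1$ generators through shorter products. So the algebra defined by them and by $T(1)=N$ is spanned by the products of at most $N$ elements $T(f)$, with $f$ nonconstant monomials and no odd one repeated. The power sums satisfy the same relations. The corresponding products of power sums form a basis of $(P^{\otimes N})^W$, since they are triangular with respect to the orbit sums of monomials. This gives the homomorphism.

Finally, $e(f_0,\dots,f_N)$ contains the term $\pm N!\,T(f_0\cdots f_N)$, which proves the last assertion. $\square$

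Let $\mathfrak h^\circ\subset\mathfrak h$ be the set of regular elements, and let $\Lambda$ be the exterior algebra on $\psi_i^\pm$, $1\le i\le N$. Write $D(\cdot)$ for algebraic differential operators. Filter $D(\mathfrak h^\circ)\otimes\Lambda$ by $\deg\partial_i=2$, $\deg\psi_i^\pm=1$. The next lemma is a variant of the free field realizations in [BMR] and [AKM].

**Lemma 3.3.** – *There is a filtered homomorphism $\rho:A_0(U)\to D(\mathfrak h^\circ)\otimes\Lambda$ such that $\rho(o(T(f)))$ has the symbol $\sum_if(x_i,\partial_i,\psi_i^\pm)$. Modulo the $\psi_i^\pm$, it gives the action on the weight zero space $\mathbb C[\mathfrak g]^G=\mathbb C[\mathfrak h]^W$ of $V$.*

*Proof.* – Let $\mathfrak g^\circ$ be the variety of matrices $X$ with distinct eigenvalues, together with an ordering $x_1,\dots,x_N$ of them. It is étale over $\mathfrak g$, so $\mathcal B$ extends to it (see [MSV]). We obtain a complex $C^\circ\supset C$ with cohomology $V^\circ$.

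We first compute the $Q_1$-cohomology of $C^\circ$. Restriction to diagonal $X$ identifies $G$-invariants with torus invariants. For $i\ne j$ and $r\ge0$ we have

$$Q_1\partial^{r+1}X_{ij}=\pm(x_i-x_j)\partial^r\psi^-_{ij}+\cdots,\qquad Q_1\partial^r\psi^+_{ij}=\pm(x_i-x_j)\partial^rY_{ij}+\cdots.$$

The omitted terms, and the images of all other variables, are at least quadratic in the variables of positive weight. The linear part is a Koszul differential which pairs off all off-diagonal variables. The filtration by the number of variables of positive weight is finite in each weight. Hence restriction to diagonal matrices is a quasi-isomorphism onto

$$\mathbb C[\mathfrak h^\circ]\,[\partial^{r+1}X_{ii},\ \partial^rY_{ii},\ \partial^r\psi^\pm_{ii}].$$

Let $\Pi_i$ be the spectral projectors of $X$. Functions on $\mathfrak h^\circ$ are $Q$-cocycles, and therefore so are

$$y_i=D_0x_i=\operatorname{tr}(Y\Pi_i),\qquad\psi_i^\pm=D_\pm x_i=\operatorname{tr}(\psi^\pm\Pi_i).$$

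Their symbols restrict to $Y_{ii}$ and $\psi^\pm_{ii}$. It follows that every class in $V^\circ$ of degree $\le d$ is a normally ordered polynomial of degree $\le d$ in these cocycles and their derivatives. Moreover, $T(f)=\sum_if(x_i,y_i,\psi_i^\pm)$ modulo lower degree.

We have $\operatorname{tr}\Pi_i\Pi_j=\delta_{ij}$ and $\operatorname{tr}\Pi_i\,d\Pi_j=0$. So the $\psi_i^\pm$ generate an algebra $\mathcal F$ of symplectic fermions. The derivative of $\Pi_j$ in the direction $\Pi_i$ is zero, so $\mathcal F$ commutes with the subalgebra $\mathcal D$ generated by $\mathbb C[\mathfrak h^\circ]$ and the $y_i$. Since $\mathcal F$ is simple, $V^\circ=\mathcal D\otimes\mathcal F$.

Let $\widetilde{\mathcal F}$ be the $\mathcal F$-module freely generated by a vector killed by the positive modes. The top of $\mathcal D\otimes\widetilde{\mathcal F}$ is $\mathbb C[\mathfrak h^\circ]\otimes\Lambda$. Functions and the $o(\psi_i^\pm)$ act on it by multiplication, and $o(y_i)$ acts as $\partial_i$ plus a function. By (2.3), the action of $A_0(U)$ on this top is the required $\rho$. The last assertion follows by passing to the quotient $\mathcal F$ of $\widetilde{\mathcal F}$. $\square$

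**Theorem 3.1.** – *We have $U=V$ and $\operatorname{gr}A_0\cong(P^{\otimes N})^W$ for the filtration by degree. There is a surjective homomorphism*

$$\pi:A_0\longrightarrow D(\mathfrak h)^W\tag{3.2}$$

*with nilpotent kernel. It sends $\Delta$ to $0$ and $J+N^2/2$ to $E+N/2$, where $E=\sum x_i\partial_i$.*

*Proof.* – By (2.3), $\operatorname{gr}A_0(U)$ is a quotient of $\overline U$. Consider the composition

$$(P^{\otimes N})^W\twoheadrightarrow\overline U\twoheadrightarrow\operatorname{gr}A_0(U)\longrightarrow\operatorname{gr}\big(D(\mathfrak h^\circ)\otimes\Lambda\big).$$

By Lemma 3.3 it is the natural inclusion. Hence the first two maps are isomorphisms and $\rho$ is injective. In particular, the kernel of the action of $A_0(U)$ on $\mathbb C[\mathfrak g]^G$ is nilpotent.

The element $\Delta$ lies in this kernel. If the $U$-module $V/U$ were nonzero, its top would therefore have weight zero. But $\mathbb C[\mathfrak g]^G\subset U$. Thus $U=V$.

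Zero modes of elements of $C$ act on $\mathbb C[\mathfrak g]^G$ by invariant polynomial differential operators. By Harish-Chandra's theorem [HC], their radial parts, conjugated by $\prod_{i<j}(x_i-x_j)$, belong to $D(\mathfrak h)^W$. This defines $\pi$. It is surjective, since the symbols $\sum_ix_i^ay_i^b$ generate $\mathbb C[\mathfrak h\oplus\mathfrak h^*]^W$. Finally, $J$ acts on $\mathbb C[\mathfrak g]^G$ as the Euler operator, so $\pi(J)=E-\binom N2$. $\square$

**Corollary 3.1.** – *The algebra $V$ is strongly generated by finitely many fields with charges between $-N$ and $N$. The algebra $R_V$ is finite over its subalgebra generated by $\operatorname{tr}X^k$ and $\operatorname{tr}Y^k$, $1\le k\le N$.*

*Proof.* – The algebra $\operatorname{gr}R_V$ is a quotient of $\overline U$. Apply Lemma 3.2. $\square$

Strong generation by these fields is the main theorem of [He]. We have not used that theorem.

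**Corollary 3.2.** – *Let $\mathfrak h_0=\mathfrak h\cap\mathfrak{sl}_N$. The simple $0$-positive $V_N$-modules correspond bijectively to the simple $D(\mathfrak h_0)^W$-modules. None of them is $0$-ordinary.*

*Proof.* – The map $\pi$ is the tensor product of the analogous maps for the two factors in (2.2). Hence $A_0(V_N)$ maps onto $D(\mathfrak h_0)^W$ with nilpotent kernel. The latter algebra is simple and infinite-dimensional. $\square$

## 4. Highest weight modules

We call a rational $\epsilon\in(0,1)$ *generic* if its denominator exceeds $N$. We write $p(N)$ for the number of partitions of $N$.

We shall use the standard spanning property of strong generators. If a module is generated by a vector killed by their modes of negative $\epsilon$-degree, then it is spanned by ordered products of their remaining modes applied to this vector.

**Lemma 4.1.** – *For generic $\epsilon$ there are finitely many simple $\epsilon$-positive modules. They are $\epsilon$-ordinary, $\Delta$ and $J$ are scalar on their tops, and the supertraces of $A_\epsilon$ on these tops are linearly independent.*

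*Proof.* – By Corollary 3.1, $A_\epsilon$ is finite-dimensional and has charge zero. Together with the spanning property, this gives all but the last assertion.

The parity automorphism belongs to the connected group generated by the ghost number. It therefore fixes each simple factor of $A_\epsilon/\operatorname{rad}A_\epsilon$. So this quotient is a product of matrix superalgebras, and their supertraces are independent. $\square$

Now let $\epsilon\in[0,1)$ be any rational number. Let $\mathcal O_\pm$ be the category of $A_\epsilon$-modules which are sums of finite-dimensional generalized eigenspaces of $J$, with eigenvalues in finitely many sets $j\pm\mathbb Z_{\ge0}$.

**Lemma 4.2.** – *Let $\epsilon'>\epsilon$ be generic, with no fraction of denominator $\le N$ strictly between them. The simple $\epsilon'$-positive modules are exactly the simple $\epsilon$-positive modules whose top belongs to $\mathcal O_+$. The same holds for $\epsilon'<\epsilon$ and $\mathcal O_-$.*

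*Proof.* – Consider a mode of a strong generator of charge $j$, where $|j|\le N$. Its $\epsilon'$-degree is negative exactly when its $\epsilon$-degree is negative, or when that degree is zero and $j<0$. Apply the spanning property to a vector in the $\epsilon'$-top for one inclusion. For the other, apply it to an eigenvector of lowest charge in the $\epsilon$-top. The case $\epsilon'<\epsilon$ is symmetric. $\square$

In particular, the simple highest weight modules are the simple $\epsilon'$-positive modules for $\epsilon'$ slightly less than $1/2$.

For $0<\epsilon<1$, the objects of $\mathcal O_\pm$ and the $\epsilon$-ordinary modules have finite length. Indeed, each of the finitely many possible simple subquotients contributes to a fixed finite-dimensional eigenspace.

**Theorem 4.1.** – *For every generic $\epsilon$ there are exactly $p(N)$ simple $\epsilon$-positive modules.*

*Proof.* – By Theorem 3.1, the simple objects of $\mathcal O_+$ for $A_0$ are modules over $D(\mathfrak h)^W$. This algebra is Morita equivalent to $D(\mathfrak h)\rtimes W$. By Kashiwara's lemma, these objects are

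$$\operatorname{Hom}_W(\chi,\mathbb C[\mathfrak h]),\qquad\chi\in\operatorname{Irr}W.\tag{4.1}$$

This proves the theorem for $0<\epsilon<1/N$. By Lemma 4.2, it remains to show that $\mathcal O_+$ and $\mathcal O_-$ have equally many simple objects when $\epsilon\in(0,1)$ has denominator $m\le N$.

For $M\in\mathcal O_\pm$ and $a\in A_\epsilon$ of charge zero, set

$$\chi_M(a)=\sum_j\operatorname{str}_{M_j}(a)\,t^j.$$

The functionals $\chi_M$ of the simple objects of $\mathcal O_+$ are linearly independent. To see this, take the lowest power of $t$ in a relation and apply Lemmas 4.1 and 4.2. The same is true for $\mathcal O_-$.

Let $k=\lfloor N/m\rfloor$. Let $S=\mathbb C[r_1,\dots,r_k]$ act through the images of $\operatorname{tr}X^m,\dots,\operatorname{tr}X^{km}$ in $A_\epsilon$. Let $M\in\mathcal O_+$ be simple, and filter it by applying the weight filtration of $A_\epsilon$ to its lowest charge space.

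The $R_V$-module $\operatorname{gr}M$ is finitely generated. It is killed by all $\operatorname{tr}Y^i$, and by $\operatorname{tr}X^i$ for $m\nmid i$. By Corollary 3.1, $M$ is finitely generated over $S$.

The $r_i$ have weight zero, so the operators $\operatorname{ad}r_i$ are locally nilpotent. Hence $A_\epsilon$ acts on the $S$-module $M$ by differential operators. These extend uniquely to localizations, so $A_\epsilon$ acts on the local cohomology $H^i_{\mathfrak m}(M)$, where $\mathfrak m=(r_1,\dots,r_k)$. These modules belong to $\mathcal O_-$. We claim that

$$\chi_M(a)=\sum_i(-1)^i\chi_{H^i_{\mathfrak m}(M)}(a),\tag{4.2}$$

where both sides are summed to rational functions of $t$ times a complex power of $t$.

Choose a finite graded free resolution of $M$ over $S$. The functor of differential operators out of a free module is exact, so $a$ lifts to a chain map given by differential operators of charge zero. It is therefore enough to check (4.2) for such an operator on $S$ itself.

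Its diagonal entry on the monomial $r^\alpha$ is a polynomial $f(\alpha)$. The only local cohomology of $S$ is $H^k_{\mathfrak m}(S)$, with basis $r^\alpha$, all $\alpha_i<0$. Thus (4.2) follows from the identity of rational functions

$$\sum_{n\ge0}f(n)t^n=-\sum_{n<0}f(n)t^n,$$

applied in each variable.

By (4.2), the span of the $\chi_M$ for $\mathcal O_+$ is contained in the span for $\mathcal O_-$. Interchanging $X$ with $Y$, and $\Delta$ with $\Delta+J$, gives the opposite inclusion. $\square$

## 5. Trace functions and elliptic integrals

Let $q=e^{2\pi i\tau}$ and $\Omega=2\pi i(\mathbb Z+\mathbb Z\tau)$. Define the *height* of $s\in\mathbb C$ by $|e^s|=|q|^{\operatorname{ht}s}$. Set

$$\theta(s)=(e^{s/2}-e^{-s/2})\prod_{n\ge1}\frac{(1-q^ne^s)(1-q^ne^{-s})}{(1-q^n)^2},\qquad E_k=\frac{d^k}{ds^k}\log\theta.$$

Then $E_1(s)=s^{-1}-\sum_{k\ge1}G_{2k}s^{2k-1}$, where the $G_{2k}$ are Eisenstein series. We give $E_k$ and $G_k$ the *modular weight* $k$, and $\theta$ the modular weight $-1$. The functions $\widehat E_1=E_1+\operatorname{ht}$ and $\widehat E_k=E_k$, $k\ge2$, are $\Omega$-periodic.

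Recall the Kronecker function

$$K(s,t)=\frac{\theta(s+t)}{\theta(s)\theta(t)}=\sum_{k\ge0}g_k(s)t^{k-1}.\tag{5.1}$$

For $0<\operatorname{ht}t<1$ it equals $-\sum_ne^{nt}/(1-q^ne^s)$. The coefficient $g_k$ is a polynomial of modular weight $k$ in the $E_j$ and $G_{2j}$. We have $g_1=E_1$, and $g_k$ is regular at $0$ for $k\ge2$. Replacing $E_1$ by $\widehat E_1$ multiplies $K$ by $e^{t\operatorname{ht}s}$.

Let $\mathcal H\subset\mathcal B$ be the space of vectors of charge zero which are killed by the nonnegative modes of the gauge currents. It consists of cocycles, is graded by weight, and is stable under $J_1$.

For rational $0<\epsilon<1$, let $\mathcal K_\epsilon$ be the complexified Grothendieck group of $\epsilon$-ordinary $V$-modules, in which a change of parity acts as $-1$. On it we consider the formal series

$$Z_M(v)=\operatorname{str}_M\ o(v)\,q^\Delta e^{u(J+N^2/2)},\qquad v\in\mathcal H.\tag{5.2}$$

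Let $a\in\mathbb R^N$ satisfy $a_i-a_j+\epsilon\notin\mathbb Z$ for all $i,j$. Let $\mathcal B_a$ be the Fock module whose generator is killed by $X_{ij,-n}$ if $n+\epsilon+a_i-a_j<0$, and by $Y_{ji,n}$ otherwise.

The vectors of $\mathcal B_a\otimes\mathcal E$ which have $\mathfrak h$-weight zero and are killed by the zero modes of the $b_{ii}$ form a complex, on which $C$ acts. Its cohomology $M_a$ is a $V$-module. It is $\epsilon$-ordinary. Indeed, $\Delta_\epsilon+a$ has only finitely many eigenvalues on $\mathcal B_a\otimes\mathcal E$ below any bound, counted with multiplicity, and it equals $\Delta_\epsilon$ on the complex.

Write $z_{ij}=z_i-z_j$. Let $\oint_a$ denote the mean value over the circles $\operatorname{ht}z_i=a_i$ in $\mathbb C/2\pi i\mathbb Z$. Set

$$F_v=\frac{\prod_{i\ne j}\theta(z_{ij})}{\prod_{i,j}\theta(u+z_{ij})}\ \langle v\rangle.\tag{5.3}$$

Here $\langle v\rangle$ is the sum over complete Wick pairings in $v$. The contraction of $Y_{ji}(w)$ with $X_{ij}(w')$ is

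$$-K(u+z_{ij},w'-w)-(w-w')^{-1},$$

and its derivatives are taken at $w=w'=0$. Let $\widehat F_v$ be the result of replacing $E_1$ by $\widehat E_1$ in $\langle v\rangle$.

**Lemma 5.1.** – *For $v\in\mathcal H$ we have $Z_{M_a}(v)=\pm\oint_aF_v$, with a sign independent of $v$. The series converges for $\operatorname{ht}u$ near $\epsilon$. Moreover,*

$$\widehat F_v=F_{\exp(\operatorname{ht}(u)J_1)v}.\tag{5.4}$$

*In particular, $F_v$ is elliptic in each $z_i$.*

*Proof.* – Insert the torus element $e^z$ in the supertrace over the Fock spaces, and put $\lambda=q^ne^{u+z_{ij}}$. The pair $X_{ij,-n},Y_{ji,n}$ contributes $1/(1-\lambda)$ or $\lambda^{-1}/(1-\lambda^{-1})$, according to its polarization. These differ by a sign. In both cases the mean value of $Y_{ji,n}X_{ij,-n}$ is $1/(1-\lambda)$.

The ghosts give the numerator in (5.3), and Wick's theorem gives $\langle v\rangle$. The series converge for heights near $a$ and $\epsilon$. Taking the constant term in $e^z$ and passing to cohomology proves the first assertion.

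Replacing $E_1$ by $\widehat E_1$ amounts to multiplying $X_{ij}(w)$ by $e^{hw}$ and $Y_{ji}(w)$ by $e^{-hw}$, where $h=\operatorname{ht}(u+z_{ij})$. This is the action of $\exp(\operatorname{ht}(u)J_1)$ times the exponential of the first mode of a gauge current. The second factor fixes $v$. $\square$

Let $\mathcal Q_n$ be the algebra of functions generated by the $G_{2k}$ and the $\widehat E_k(s)$, where $s$ runs through the nonzero forms $z_i-z_j+ru$ with $i,j\le n$ and $r\in\mathbb Z$. The elements of $\mathcal Q_1$ depend only on $u$ and $\tau$. Comparing residues and the value at $z=0$ gives

$$\frac{\theta(z)\theta(-z)}{\theta(u+z)\theta(u-z)}=\frac{\theta(u)^2}{\theta(2u)}\big(2\widehat E_1(u)-\widehat E_1(u+z)-\widehat E_1(u-z)\big).$$

Hence, if $v$ has weight $d$, then $\widehat F_v$ belongs to $\Theta\mathcal Q_N$ and has modular weight $d+N$, where

$$\Theta=\theta(u)^{-N}\big(\theta(u)^2/\theta(2u)\big)^{\binom N2}.$$

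We take residues of elements of $\mathcal Q_n$ at $z_n=z_j+ru$ with all heights frozen at this point. Such a residue belongs to $\mathcal Q_{n-1}$ and has modular weight lower by one. The next lemma is a form of the averaging of contour integrals in [OP] and [LZ].

**Lemma 5.2.** – *For $n\ge2$, the operation $\int_0^1da\oint_{\operatorname{ht}z_n=a}$ maps $\mathcal Q_n$ to $\mathcal Q_{n-1}$ and preserves the modular weight.*

*Proof.* – Put $\widehat E=\widehat E_1(z_n-z_1)$. The differences $\widehat E_1(z_n-z_j+ru)-\widehat E$ are meromorphic in $z_n$. So it is enough to treat $f=f_0\widehat E^k$, with $f_0\in\mathcal Q_n$ meromorphic in $z_n$.

Let $f_1=f_0\widehat E^{k+1}/(k+1)$. The function $a\mapsto\oint_af_1$ has period $1$. Its derivative is $\oint_af$, and at the heights of the poles it jumps by the residues. Hence $\int_0^1da\oint_af=\pm\sum\operatorname{Res}f_1$, which has the modular weight of $f$. $\square$

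Let $\mu$ be a partition of $N$ with $\ell=\ell(\mu)$ parts, let $m\ge2$, and let $u$ be non-torsion. Divide the variables $z_i$ into blocks of sizes $\mu_1,\dots,\mu_\ell$. In a block $z_1,\dots,z_n$, take successively for $k=1,\dots,n-1$ the sum of the residues at

$$z_{k+1}=z_1+ju,\qquad j\equiv k\pmod m.\tag{5.5}$$

Denote this operation, performed in all blocks, by $R_{\mu,m}$. For $m>N$ only $j=k$ contributes, and then we omit $m$ from the notation.

There remain $\ell$ variables. By Lemma 5.2,

$$\Phi_{\mu,m}(v)=\int_{[0,1]^\ell}da\oint_aR_{\mu,m}\widehat F_v\tag{5.6}$$

belongs to $\Theta\mathcal Q_1$ and has modular weight $d+\ell$. It is a polynomial in $\operatorname{ht}u$ with meromorphic coefficients. For $s\in\mathbb R$, let $\Phi^s_{\mu,m}(v)$ be the meromorphic function obtained by replacing $\operatorname{ht}u$ by $s$, and set

$$Z^s_{\mu,m}(v)=\Phi^s_{\mu,m}(e^{-sJ_1}v).\tag{5.7}$$

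**Lemma 5.3.** – *If $\epsilon\in(0,1)$ has denominator $m$, then $Z^\epsilon_{\mu,m}$ is the trace of a linear combination of the classes $[M_a]\in\mathcal K_\epsilon$.*

*Proof.* – Let $\operatorname{ht}u=\epsilon$. By (5.4), $Z^\epsilon_{\mu,m}(v)$ is the average of the integrals $\oint_aR_{\mu,m}F_v$. These are constant in $a$ on the chambers cut out by the hyperplanes $a_i-a_j\in\frac1m\mathbb Z$. So the average is a finite combination of them with constant coefficients.

Fix a point of a chamber. In each block, put $z_{k+1}$ at the heights $\operatorname{ht}z_1+k\epsilon\pm\delta_k$, where $0<\delta_1\ll\delta_2\ll\cdots\ll1$. Integrate over $z_2,z_3,\dots$ in turn. By ellipticity, the difference of the two integrals over $z_{k+1}$ is, up to sign, the sum of the residues (5.5). Now apply Lemma 5.1. $\square$

To separate these traces we examine the pole at $u=0$. A *test vector* of weight $d$ is a normally ordered product $v$ of elements $T(x^{a_i}y^{b_i})$ with $\sum a_i=\sum b_i=d$. It belongs to $\mathcal H$. Let $\bar v$ be the corresponding product of polynomials on $\mathfrak g\oplus\mathfrak g$.

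The operator $\pi(o(v))$ has order $d$ and symbol $\bar v|_{\mathfrak h\oplus\mathfrak h}$. These operators span the charge zero part of $D(\mathfrak h)^W$.

We say that a functional $Z$ has *order* $\le\ell$ if $u^{d+\ell}Z(v)$ is regular at $u=0$ for all test vectors. The value at $u=0$ is the *$\ell$-symbol* of $Z$.

For $\sigma\in W$ and $D\in D(\mathfrak h)$, set

$$\phi_\sigma(D)=\operatorname{tr}_{\mathbb C[\mathfrak h]}\big(D\sigma e^{u(E+N/2)}\big).$$

On invariant operators this depends only on the cycle type $\nu$ of $\sigma$, and we write $\phi_\nu$.

**Lemma 5.4.** –

1) *The functional $v\mapsto\phi_\nu(\pi(o(v)))$ has order $\le\ell(\nu)$, with symbol*
$$\gamma_\nu(v)=(-1)^{d+\ell(\nu)}\int_{\mathfrak h^\sigma}\bar v(x,\bar x)\,e^{-|x|^2}.$$
*Here the measure is the product, over the cycles, of Lebesgue measures giving the unit disc mass one. The $\gamma_\nu$ with a given $\ell(\nu)$ are linearly independent.*

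2) *Suppose that $\sum a_\nu\phi_\nu(D)$ is regular at $u=2\pi i/m$ for all $D\in D(\mathfrak h)^W$. Then $a_\nu=0$ whenever $m$ divides a part of $\nu$.*

*Proof.* – 1) Diagonalize $\sigma$ in an orthonormal basis, and use the formula $\operatorname{tr}(x^k\partial^kt^{x\partial})=k!\,t^k/(1-t)^{k+1}$. This gives the order and the symbol.

Given $\nu$, choose $f\in\mathbb C[\mathfrak h]^W$, homogeneous with real coefficients, which is nonzero on $\mathfrak h^\sigma$ and vanishes on the subspaces belonging to the other partitions of the same length. Then $f(x)f(y)$ separates $\gamma_\nu$ from the others.

2) Averaging over $W$, we obtain a class function $a$ such that $\phi=\sum_\sigma a(\sigma)\phi_\sigma$ is regular on all of $D(\mathfrak h)$. For a linear function $l$ we have

$$\phi_\sigma(lD)=e^u\phi_\sigma(D\,\sigma l),$$

and the same holds with $e^{-u}$ for constant vector fields. Consider the operation which sends $\phi$ to the functional

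$$D\mapsto e^{-u}\phi(lD)-\phi(D\,\sigma'l).$$

It preserves regularity. For a polynomial $f$, it sends $\phi_\sigma(\,\cdot\,f)$ to $\phi_\sigma(\,\cdot\,f(\sigma l-\sigma'l))$.

Suppose $a(\sigma)\ne0$. Apply one such operation for each $\sigma'\ne\sigma$, choosing $l$ with $\sigma l\ne\sigma'l$. We find that $\phi_\sigma$ is regular on a nonzero left ideal. By the identities above, it is regular on the two-sided ideal generated by it, which is $D(\mathfrak h)$. Hence $\phi_\sigma(1)=e^{Nu/2}/\prod_i(1-e^{\nu_iu})$ is regular. $\square$

**Lemma 5.5.** – *The functional $Z^s_{\mu,m}$ has order $\le\ell(\mu)$. There are linear functionals $\lambda_{n,m}$ on $\mathbb C[\mathfrak{gl}_n\oplus\mathfrak{gl}_n]$ such that its symbol is obtained by restricting $\bar v$ to block diagonal matrices and applying $\bigotimes_i\lambda_{\mu_i,m}$. If $m\nmid n$, then $\lambda_{n,m}(1)\ne0$.*

*Proof.* – After replacing $\operatorname{ht}u$ by $s$, an element of $\Theta\mathcal Q_1$ of modular weight $k$ has the form $\mathrm{const}\cdot u^{-k}+O(u^{1-k})$. The constant does not depend on $s$ or $\tau$. Since $J_1$ lowers the weight, the order is as stated and the symbol does not depend on $s$.

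Take $s=0$ and let $u\to0$ along the imaginary axis. The average (5.6) is then a finite combination of integrals over fixed circles of distinct heights. In each block substitute $z_i=z_1+u\zeta_i$.

The factors of the theta quotient in (5.3) which join different blocks tend to $1$. Contractions between different blocks, and contractions involving derivatives, stay bounded. So the leading term is a product over the blocks. The functional $\lambda_{n,m}$ is the iterated residue of $\prod_{i\ne j}\zeta_{ij}/(1+\zeta_{ij})$ times the Wick sum with contractions $-1/(1+\zeta_{ij})$.

We compute $\lambda_{n,m}(1)$. Suppose that $\zeta_1,\dots,\zeta_k$ occupy the integers $r,\dots,r+k-1$. Their interaction with a further variable $\zeta$ is

$$\frac{(\zeta-r)(\zeta-r-k+1)}{(\zeta-r+1)(\zeta-r-k)}.$$

Its residues at $r+k$ and at $r-1$ are $k/(k+1)$ and $-k/(k+1)$. Record a string by the symbol $e_r$, with $r$ taken modulo $m$. Up to a positive factor, the $k$-th step is

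$$e_r\mapsto[r\equiv0]\,e_r-[r\equiv k+1]\,e_{r-1},$$

where a bracket is $1$ if the congruence holds and $0$ otherwise.

We start from $e_0$. It is unchanged unless $k\equiv-1$, when it becomes $e_0-e_{-1}$. The next step turns this into $e_0$ if $m>2$, and into $2e_0$ if $m=2$. Hence $\lambda_{n,m}(1)>0$ for $m\nmid n$. $\square$

There is a bound $n_0\ge N$, independent of $v$, such that all the functions (5.7) have poles only at torsion points of order $\le n_0$. The fractions with denominators $\le n_0$ divide $(0,1)$ into open intervals $I$.

By Section 4, the space $\mathcal K_I=\mathcal K_\epsilon$ does not depend on $\epsilon\in I$ and has dimension $p(N)$. It contains $\mathcal K_\epsilon$ for each endpoint $\epsilon\ne0,1$ of $I$. We identify a function (5.7) with its Fourier expansion in the domain $\operatorname{ht}u\in I$.

**Theorem 5.1.** – *For each $s$, the $p(N)$ functionals $Z^s_\mu$ form a basis of a space $\mathcal T$ which does not depend on $s$. For each $I$, the trace is an isomorphism $\mathcal K_I\to\mathcal T$. The symbol of $Z^s_\mu$ is a nonzero multiple of $\gamma_\mu$.*

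*Proof.* – By Lemma 5.3, $Z^s_\mu$ belongs to the image of $\mathcal K_I$ for all rational $s\in I$. Each $Z^s_\mu(v)$ is a polynomial in $s$, and the image is finite-dimensional. Hence the same is true for all $s$.

Take for $I$ the interval adjacent to $0$. By Theorem 3.1 and (4.1), the constant term in $q$ of any trace $Z$ from $\mathcal K_I$ has the form

$$v\mapsto\sum_\nu a_\nu\,\phi_\nu(\pi(o(v))).\tag{5.8}$$

Suppose that $Z$ is a combination of the $Z^s_\mu$ and has order $\le\ell$. By Lemma 5.4, $a_\nu=0$ for $\ell(\nu)>\ell$, and the constant term in $q$ of its $\ell$-symbol is

$$\sum_{\ell(\nu)=\ell}a_\nu\gamma_\nu.\tag{5.9}$$

Apply this to $\mathfrak{gl}_n$ and the partition $(n)$. For $m>n$, we find that $\lambda_{n,m}$ is a nonzero multiple of $\gamma_{(n)}$ on test vectors. The functional $\gamma_\mu$ is the product of the $\gamma_{(\mu_i)}$ in the sense of Lemma 5.5. This gives the last assertion.

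Considering the partitions of greatest length in a relation, we see that the $Z^s_\mu$ are linearly independent for each $s$. Since $\dim\mathcal K_I=p(N)$ for every $I$, the theorem follows. $\square$

## 6. Ordinary modules and characters

**Theorem 6.1.** – *Let $\epsilon\in(0,1)$ have denominator $m$. The number of simple $\epsilon$-ordinary modules, over $V$ or over $V_N$, equals the number of partitions $\mu$ of $N$ with no part divisible by $m$. The trace identifies $\mathcal K_\epsilon$ with the span of the $Z^\epsilon_\mu$ for these $\mu$. Every simple $\epsilon$-ordinary $V$-module is a composition factor of some $M_a$.*

*Proof.* – Call these partitions *allowed*.

We begin with the lower bound. By Lemma 5.3, each $Z^\epsilon_{\mu,m}$ is the trace of a combination of the $[M_a]$. By Theorem 5.1, it belongs to $\mathcal T$. Applying (5.9) to $\mathfrak{gl}_n$ and $\mu=(n)$, we see that $\lambda_{n,m}$ is a multiple of $\gamma_{(n)}$ on test vectors.

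By Lemma 5.5, the symbol of $Z^\epsilon_{\mu,m}$ is therefore a nonzero multiple of $\gamma_\mu$ for each allowed $\mu$. So these traces are linearly independent.

For the upper bound, let $Z=\sum c_\mu Z^\epsilon_\mu$ be the trace of a simple $\epsilon$-ordinary module. It remains to prove that $c_\mu=0$ unless $\mu$ is allowed.

Put $u=2\pi i\epsilon\tau+\xi$. By the product formula for $\theta$, the function $Z(v)$ is a Laurent series in a root of $q$, with coefficients rational in $e^{\xi/2}$. For $\operatorname{Re}\xi<0$ and small $q$, we are in the domain of an interval $I$ for which $\mathcal K_\epsilon\subset\mathcal K_I$. Hence these coefficients are the supertraces on the eigenspaces of $\Delta_\epsilon$. They are finite sums of exponentials. It follows that

$$\sum_\mu c_\mu\Phi^\epsilon_\mu(v)\ \text{ is regular at }\ u=2\pi i\epsilon\tau\quad\text{for all }v\in\mathcal H.\tag{6.1}$$

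We now move this condition to another point of order $m$. Let $\zeta$ be the Weierstrass function of $\Omega$, and let $\eta$ be the $\mathbb R$-linear extension of its quasi-period map. Then $\eta(s)=G_2s-\operatorname{ht}s$, and

$$E_1(s+t)+\operatorname{ht}s=\big(\zeta(s+t)-\eta(s)\big)-G_2t.\tag{6.2}$$

The expression in parentheses depends only on $\Omega$, on $s$ modulo $\Omega$, and on $t$. It is homogeneous of degree $-1$.

Take an element of $\mathcal Q_1$ of modular weight $k$, and expand it at $u=u_0+t$, where $u_0$ has order $m$ and the height is frozen at $u_0$. By (6.2), the coefficient of $t^i$ has the form

$$\sum_jG_2^j\,f_j(\Omega,u_0),$$

where $f_j$ is a modular form of level $m$ and weight $k+i-2j$, viewed as a function of the pair $(\Omega,u_0)$.

Recall that $G_2$ is algebraically independent over the modular forms, and that modular forms of different weights are linearly independent (see [KZ]). The order of $\Theta$ is the same at all points of order $m$. So (6.1) asserts the vanishing of certain of these coefficients.

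For $v$ of weight $d$, the function $\Phi_\mu(v)$ has modular weight $d+\ell(\mu)$. Hence the vanishing holds separately for each length $\ell$ and each power of $G_2$. The group $SL_2(\mathbb Z)$ is transitive on the points of order $m$, so it also holds at $u_0=2\pi i/m$, which has height zero. Thus

$$Z^{(\ell)}=\sum_{\ell(\mu)=\ell}c_\mu Z^0_\mu$$

is regular at $u=2\pi i/m$.

By Lemma 5.4, only allowed partitions occur in the constant term (5.8) of $Z^{(\ell)}$. By Theorem 5.1, its $\ell$-symbol is a sum of nonzero multiples of the $c_\mu\gamma_\mu$. Comparing with (5.9), we obtain $c_\mu=0$ unless $\mu$ is allowed. $\square$

We turn to the characters $\operatorname{ch}M=\operatorname{str}_Mq^{L_0-c/24}e^{\xi J}$ of $V_N$-modules, regarded as meromorphic functions. Set

$$\theta_n(s)=q^{n^2/8}e^{ns/2}\theta(s+n\pi i\tau),\qquad\frac{\theta_n(n\xi+t)}{\theta_n(n\xi)\,\theta(t)}=\sum_{k\ge0}g_{k,n}(\xi)\,t^{k-1}.$$

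Up to normalization, $\theta_n$ is Jacobi's $\vartheta_1$ or $\vartheta_4$, according to the parity of $n$, and the $g_{k,n}$ are twisted Eisenstein series. Up to constant factors, the functions of [LPY] are

$$\mathcal J_\mu=\frac{\theta_1(\xi)}{\theta_N(N\xi)}\ \sum_{i=1}^{\ell}\ \sum_{\mathcal S}\ \prod_{B\in\mathcal S}(|B|-1)!\ g_{|B|,\mu_B}(\xi).\tag{6.3}$$

Here $\mathcal S$ runs through the set partitions of $\{1,\dots,\ell\}\setminus\{i\}$, and $\mu_B=\sum_{j\in B}\mu_j$.

**Theorem 6.2.** –

1) *The algebra $V_N$ has exactly $p(N)$ simple highest weight modules. Their characters span the same space as the $\mathcal J_\mu$, where $\mu$ runs through all partitions of $N$.*

2) *The number of simple ordinary $V_N$-modules equals the number of partitions of $N$ into odd parts. Their characters span the same space as the $\mathcal J_\mu$ for these partitions.*

*Proof.* – The numbers are given by Theorems 4.1 and 6.1, together with Remark 2.1. For $u=\pi i\tau+\xi$ we have

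$$\operatorname{ch}M=-\frac{\theta_1(\xi)}{\theta_N(N\xi)}\ \theta(Nu)\,Z_{M\otimes V_{\rm free}}(1).$$

By Theorems 5.1 and 6.1, it remains to show that $\theta(Nu)\Phi_\mu^{1/2}(1)$ is, up to sign, the double sum in (6.3). We use the Frobenius determinant, as is done for the Schur index in [BDF] and [HO]:

$$\frac{\prod_{i<j}\theta(x_i-x_j)\theta(y_j-y_i)}{\prod_{i,j}\theta(x_i-y_j)}=\frac{\theta(t)}{\theta\big(t+\sum_i(x_i-y_i)\big)}\det K(x_i-y_j,t).$$

The function $F_1$ is the left side at $x_i=z_i+u$, $y_i=z_i$. Up to sign, the residue at $y_{k+1}=x_k$ deletes these two variables. Denoting the first variables of the blocks by $y_1,\dots,y_\ell$, we obtain

$$R_\mu F_1=\pm\frac{\theta(t)}{\theta(t+Nu)}\det K(y_i-y_j+\mu_iu,t).$$

Let $\operatorname{ht}u=0$, and give the $y_i$ distinct heights in $(0,1)$. With $\rho_n=q^ne^t$ we have

$$K(s,t)=-\sum_n\frac{e^{ns}\rho_n^{\,\delta}}{1-\rho_n},$$

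where $\delta=0$ for $0<\operatorname{ht}s<1$, and $\delta=1$ for $-1<\operatorname{ht}s<0$.

Expand the determinant. A cycle on a set $B$ of $k\ge2$ indices contributes to the integral, with its sign,

$$-\sum_n\frac{e^{n\mu_Bu}\rho_n^{\,r}}{(1-\rho_n)^k},$$

where $r$ is the number of its steps that increase the height. By Euler's formula for the Eulerian polynomials, the sum of $\rho^r/(1-\rho)^k$ over the cycles on $B$ is $(\rho\,\partial_\rho)^{k-1}(1-\rho)^{-1}$. Therefore

$$\Phi^0_\mu(1)=\pm\frac{\theta(t)}{\theta(t+Nu)}\sum_{\mathcal S}\prod_{B\in\mathcal S}\partial_t^{|B|-1}K(\mu_Bu,t),$$

where now $\mathcal S$ runs through the set partitions of $\{1,\dots,\ell\}$.

Separate the term $1/t$ from each $K$. The sum of $\prod_B(-1)^{|B|-1}(|B|-1)!$ over the partitions of a set with at least two elements is zero. So the singular terms cancel unless they involve exactly one index. Letting $t\to0$ gives

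$$\theta(Nu)\,\Phi^0_\mu(1)=\pm\sum_{i=1}^\ell\sum_{\mathcal S}\prod_{B\in\mathcal S}(|B|-1)!\ g_{|B|}(\mu_Bu),\tag{6.4}$$

with $\mathcal S$ as in (6.3).

The function $\theta(Nu)\Theta$ is elliptic. Hence $\theta(Nu)\Phi_\mu(1)$ is an $\Omega$-periodic polynomial in $\operatorname{ht}u$ with meromorphic coefficients. The same is true of the right side of (6.4) with $E_1$ replaced by $\widehat E_1$. These two polynomials agree at $0$, hence by periodicity at all integers, hence identically. Evaluating them at $1/2$ and putting $u=\pi i\tau+\xi$ gives (6.3). $\square$

*Remark 6.1.* – For $N=2,3,\dots,8$ the numbers of simple ordinary modules are $1,2,2,3,4,5,6$. Thus the vacuum is the only one just when $N=2$. The second part of Theorem 6.2 also explains the observation in [LPY] that only partitions into odd parts occur in the vacuum character.

*Remark 6.2.* – Theorem 6.2 gives the number of simple modules and the span of their characters. It does not give the coefficients of an individual irreducible character in terms of the $\mathcal J_\mu$. We have also not treated the logarithmic characters considered in [LPY].
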